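# Ordering Transition and Phase Stiffness of the Villain Model at Large Anisotropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Correlation inequalities and reflection positivity are used to locate the zero-field transition of the anisotropic Villain model at large mass anisotropy $\Gamma$. Let $q$ be the interlayer coupling and $\chi$ the susceptibility of an isolated layer. For $2q\chi<1$, correlations decay exponentially and all helicity moduli vanish. We prove the converse up to logarithms: once $q\chi$ exceeds a fixed power of $\ln\chi$, there is long-range order and all three moduli are positive. The transition line is therefore $\Gamma^2T/2=\ln\chi+O(\ln\ln\chi)$, and any decoupled phase is confined to a window of anisotropies of width $O(\ln\Gamma/\Gamma)$. We also determine the order parameter up to logarithms. The criterion holds for the cosine model as well, whose order parameter at the Kosterlitz–Thouless temperature is $\Gamma^{-1/7+o(1)}$.

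## I. Introduction

Whether a layered superconductor loses phase coherence in one step or in two is an old question. Friedel proposed that the layers decouple before they disorder individually [1], and Korshunov and Horovitz argued against this [2]. Nguyen and Sudbø simulated the anisotropic Villain model and found a single zero-field transition at $\Gamma=1$ and $\Gamma=3$ [3]. Finite-size effects restricted them to $\Gamma\lesssim4$. For larger $\Gamma$ they argued heuristically that the growing in-plane coherence length amplifies the interlayer coupling and causes three-dimensional order above the Kosterlitz–Thouless (KT) temperature.

The quantitative form of this argument is the interlayer mean-field criterion $2q\chi\approx1$ [4]. It identifies the crossover exponent with the susceptibility exponent of a layer [5], and leads to the Hikami–Tsuneto shift of the critical temperature [6]. It is supported by simulations and scaling theory for Heisenberg layers [7], and by series expansions and simulations for $XY$ layers [8].

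Half of the criterion is a theorem, since the Lieb–Rivasseau inequality excludes order when $2q\chi<1$ [9]. The standard tool for the other half is the infrared bound [10], which uses the *bare* in-plane stiffness. If $G_2$ is the correlation function of a layer and $\xi$ its correlation length, this gives order at best for $q\gtrsim[\xi G_2(\xi)]^{-2}$. Since $\chi\approx\xi^2G_2(\xi)$, it misses the criterion by a power of $\xi$. The recent proofs of the exponent $1/4$ and of the essential singularity for a single layer [11] do not remove that loss. We know of no proof of the criterion for a continuous symmetry, even at the level of exponents.

Here we prove it up to a power of $\ln\chi$. For the Villain model this is enough to fix the critical anisotropy asymptotically:

$$\Gamma_c^2=\frac2T\,\big[\ln\chi(T)+O(\ln\ln\chi(T))\big],\qquad T\downarrow T_{KT}. \tag{1}$$

*Long-range order, the in-plane stiffness, the interlayer stiffness and the divergence of the correlation length all set in at anisotropies whose differences tend to zero.* We do not prove that they coincide exactly at finite $\Gamma$, and we do not treat finite magnetic fields.

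The proof deletes and weakens bonds, which can only reduce order, until every second layer consists of small, weakly attached squares. Each square responds linearly to the spins above and below it. Reflection positivity turns this response into a bound on phase differences that involves the *renormalized* amplitude of a layer.

Section II states the results and collects the tools. Section III treats one layer and Section IV the coupled layers. Section V is a summary. Two appendices contain the infrared bound and the estimates for the helicity moduli.

## II. The Model and Definitions

### A. The model

We set $J_0=k_B=1$ and write $\sigma_x=e^{i\theta_x}$. A Villain bond of *strength* $t$ has weight

$$w(\varphi)=\sum_{n\in\mathbb Z}t^{n^2}e^{in\varphi}.$$

In the model of Ref. [3] at zero field, in-plane bonds have strength $e^{-T/2}$ and vertical bonds have strength $q=e^{-\Gamma^2T/2}$, with $\Gamma\ge1$. In the cosine model $w=e^{K\cos\varphi}/I_0(K)$, with $K=1/T$ in the planes and $K=1/(\Gamma^2T)$ between them. Strength again means the first Fourier coefficient, so $q\sim1/(2\Gamma^2T)$.

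Write $(A,B)=\langle A\bar B\rangle$, $\|A\|^2=(A,A)$ and $G(x,y)=(\sigma_x,\sigma_y)$. A subscript $S$ refers to the subgraph $S$ with free boundaries. Infinite graphs are limits of free finite ones. For a single layer the correlation function is $G_2$, and

$$\chi=\sum_xG_2(0,x),\qquad T_{KT}=\sup\{T:\chi=\infty\}.$$

It is known that $T_{KT}>0$ [12] and that $\chi\uparrow\infty$ as $T\downarrow T_{KT}$ [9].

On the periodic cube of even side $L$, put $m_L=L^{-3}\|\sum_x\sigma_x\|$. The helicity modulus $\Upsilon_\mu$ is the second derivative of the free energy per site with respect to a uniform twist in direction $\mu$.

Throughout, $T$ lies in a fixed compact subinterval of $(0,\infty)$. The constants $c,C$, and those implied by $\lesssim$ and $\asymp$, depend only on this interval. We use the maximum norm, write $B_n(x)$ for the planar square of half-side $n$ about $x$, and round lengths to integers.

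### B. Statement of the results

**Theorem 1.** *The following hold for both models.*

*(a) If $2q\chi<1$, then $G$ decays exponentially, uniformly in large $L$, and $\Upsilon_\mu\to0$ for $\mu=x,y,z$.*

*(b) If $q\chi\ge C(1+\ln\chi)^{200}$, or if $\chi=\infty$ and $q>0$, then $\liminf m_L>0$ and $\liminf\Upsilon_\mu>0$ for $\mu=x,y,z$.*

**Theorem 2.** *Suppose that the hypothesis of (b) holds and that $q$ is small. Let $\ell$ be the least integer with $q\ell^2G_2(0,\ell e_1)\ge1$. Then every limit point $m$ of $m_L$ satisfies*

$$(\ln1/q)^{-C}\le\frac{m^2}{G_2(0,\ell e_1)}\le(\ln1/q)^{C}.$$

Equation (1) follows from Theorem 1 on taking logarithms. The exponent 200 has not been optimized.

### C. Correlation inequalities

A Villain bond is the uniform limit of a chain of cosine bonds. The following inequalities for ferromagnetic plane rotors therefore hold for both models.

*Ginibre* [13]. The expectations $\langle e^{i\sum n_x\theta_x}\rangle$ are nonnegative and increase with each strength. In particular, $G$ increases when a set of sites is contracted to a single rotor.

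*Lieb–Rivasseau* [9]. Let $S$ be a subgraph containing $x$. Suppose that each bond $e=uv$ not in $S$, with $u\in S\setminus\{y\}$, has $v\notin S$. Summing over these bonds, of strengths $t_e$,

$$G(x,y)\le G_S(x,y)+\sum_eG_S(x,u)\,t_e\,G(v,y), \tag{2}$$

where $G_S(x,y)=0$ if $y\notin S$. This is the usual inequality with each bond $e$ ending on its own copy of $v$.

*Messager–Miracle-Solé* [14]. If $\Theta$ is a reflection symmetry and $x,y$ lie on the same side of it, then $G(x,y)\ge G(x,\Theta y)$.

*Dunlop* [15]. In fields with nonnegative components, products of cosines are negatively correlated with products of sines. This implies, for any site $b$,

$$G(x,y)\le G_{\setminus b}(x,y)+G(x,b)G(y,b), \tag{3}$$

where $G_{\setminus b}$ is computed with $b$ removed. To see this, fix $\theta_b=0$, so that

$$G(x,y)=2\langle\sin\theta_x\sin\theta_y\rangle+\langle\cos(\theta_x+\theta_y)\rangle .$$

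Switching off the field exerted by $b$ increases the first term to $G_{\setminus b}(x,y)$. The second term equals $2\langle\cos\theta_x\sin\theta_y\rangle$ evaluated at $\theta_b=\pi/4$, which is at most $G(x,b)G(y,b)$.

### D. Mirrors

A *mirror* $\Theta$ is a reflection symmetry of the weighted graph in a plane of sites that no bond crosses. Given the spins in that plane, the two sides are independent copies of each other. Hence $(O,\Theta O)\ge0$ whenever $O$ is supported on one side, the plane included. Below, all variables are finite real combinations of spins.

**Lemma 1.** *(a) If $\Theta D=-D$ and $O$ is supported on one side, then $\|D\|\le2\|D-O\|$.*

*(b) Let $\|d_j\|\le\varepsilon$ for $j\in\mathbb Z$. Suppose that for each $k$ there is a mirror $\Theta_k$ with $\Theta_kd_j=-d_{2k-j}$, and with all $d_j$, $j<k$, on one side. Then $\sum_j|(d_i,d_j)|\lesssim\varepsilon^2$. Consequently $\|\sum\alpha_jd_j\|^2\lesssim\varepsilon^2\sum\alpha_j^2$.*

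*Proof.* (a) We have

$$2\|D\|-2\|D-O\|\le\|O-\Theta O\|\le\|O+\Theta O\|\le2\|D-O\|.$$

(b) For $n\ge1$ the number $b_i(n)=-(d_i,d_{i+2n})$ is nonnegative and depends on $i$ only through its parity. Since $\|\sum_{n\le N}d_{i+2n}\|^2\ge0$ for all $N$, we get $\sum_nb_i(n)\le\varepsilon^2/2$. For $j\ge i+2$ take $k=\lfloor(i+j)/2\rfloor$. The Schwarz inequality for the form $(\cdot,\Theta_k\cdot)$ gives $2|(d_i,d_j)|\le b_i(k-i)+b_j(j-k)$. Now sum over $j$. ∎

## III. Results, single layer

Let $a(n)=\langle\cos\theta_0\rangle$ in $B_n$ with $\theta=0$ on the boundary, and $a(0)=1$. This is nonincreasing in $n$. Contracting the complement of two squares gives

$$G_2(u,v)\le a(\lfloor|u-v|/2\rfloor)^2. \tag{4}$$

We need a matching lower bound, and control of $a(n)$ at all scales up to the correlation length. We follow Kesten's scheme for near-critical percolation [16]. Related cluster representations and crossing estimates for rotors appear in Ref. [17].

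### A. Clusters and boundary conditions

Declare a bond $uv$ open with conditional probability $[1-w(\pi-\theta_u-\theta_v)/w(\theta_u-\theta_v)]_+$. Reflecting $\theta\to\pi-\theta$ on a cluster preserves the joint law [18]. Writing $E_D^\varphi$ for the state in $D$ with boundary angle $\varphi$, we have

$$G(u,v)=2E\big[|\cos\theta_u\cos\theta_v|;\,u\leftrightarrow v\big],\qquad a(n)=E^0_{B_n}\big[|\cos\theta_0|;\,0\leftrightarrow\partial B_n\big].$$

Call a function *increasing* if it increases with each $|\cos\theta_x|$ and with the set of open bonds. Increasing functions are positively correlated. Their expectations increase with fields along $\theta=0$ and decrease with fields along $\theta=\pi/2$.

For the cosine model this is the FKG structure found by Chayes [18]. Given all $|\cos\theta_x|$, the signs of the cosines and of the sines form two independent Ising ferromagnets, and their partition functions are log-supermodular by Griffiths' inequalities. For the Villain model, call a chain open when all its bonds are open. Reflecting the chain beyond its first closed bond shows that this event has the conditional probability given above. The statements therefore survive the limit.

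Applying infinite fields on $\partial D$ gives, for increasing $F$ in $D$,

$$E_D^{\pi/2}F\le EF\le E_D^0F. \tag{5}$$

Here $E$ is any planar state containing $D$ whose boundary conditions are free or $\theta=0$.

The two extremes are comparable, by a spin-wave argument of Mermin–Wagner type. Let $F\ge0$ depend only on a set $U$. Suppose that some function $h$, equal to 0 on $U$ and to 1 on $\partial D$, has bounded Dirichlet energy. Fix the spins in $U$, and let $Z(\varphi)$ be the partition function of the other spins with boundary angle $\varphi$. The substitution $\theta\to\theta+\varphi h$ gives

$$(\ln Z)''\ge-\|(\ln w)''\|_\infty\sum|\nabla h|^2\ge-C.$$

Since $Z$ is periodic, $\max Z\lesssim\min Z$, uniformly in the fixed spins. Thus

$$E_D^0F\asymp E_D^{\pi/2}F. \tag{6}$$

Let $\mathsf P$ be the monotone limit of $E^0_{B_n}$. It is positively associated and has all lattice symmetries. Fix a small constant $\varepsilon_0$. From now on $\xi$ denotes the least $n\ge1$ with $\mathsf P(B_n\leftrightarrow\partial B_{2n})<\varepsilon_0$, and $\xi=\infty$ if there is none.

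For any such measure, Köhler-Schindler and Tassion bound the probability of crossing a rectangle the long way from below by a universal homeomorphism of the probability of crossing it the short way [19]. So rectangles of bounded aspect ratio and size $\lesssim\xi$ are crossed with probability at least $c$. By (5) and (6), the same holds in the interior of any of the states above.

### B. Correlations below the length $\xi$

**Lemma 2.** *Let $1\le k\le n\lesssim\xi$.*

*(a) If $u,v\in B_n$ and $n'\ge13n/12$, then $G_{B_{n'}}(u,v)\gtrsim a(n)^2$.*

*(b) $a(k)^2\lesssim(n/k)\,a(n)^2$.*

*(c) If $\xi<\infty$, then $\chi\asymp\xi^2a(\xi)^2$. If $\xi=\infty$, then $\chi=\infty$.*

*Proof.* (a) Bounded $n$ is trivial. Otherwise put $j=n/50$. Intersect the events $u\leftrightarrow\partial B_j(u)$ and $v\leftrightarrow\partial B_j(v)$ with a bounded number of rectangle crossings in $B_{n+j}$ that force these two arms to connect. Positive association, (5) and (6) give $G_{B_{n'}}(u,v)\gtrsim a(2j)^2\ge a(n)^2$.

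(b) Let $\tilde a(n)$ be the $\mathsf P$-expectation of $|\cos\theta_0|\,1_{0\leftrightarrow\partial B_n}$. Equations (5) and (6) give $a(2n)\lesssim\tilde a(n)\le a(n)$. Adding a circuit and a crossing gives $\tilde a(n)\lesssim\tilde a(2n)$. Hence $\tilde a(n)\asymp a(n)\asymp a(2n)$, and we may assume $k\le n/50$.

For $j\ge8k$, let $A(k,j)$ be the correlation between the two rotors obtained by contracting $B_k$ and $\partial B_j$. By (5) and (6), $A(k,j)\lesssim\mathsf P(B_{2k}\leftrightarrow\partial B_{j/2})$. A circuit in $B_{4k}\setminus B_{2k}$ joins this crossing to an arm from 0 to $\partial B_{4k}$. Therefore

$$A(k,j)\lesssim a(j)/a(k).$$

Now work in the free square $B_{2n}$ with $y=ne_1$, where $G(0,y)\gtrsim a(n)^2$ by (a). Separate 0 from $y$ by removing, one at a time, $O(n/k)$ squares of half-side $k$ along their bisector. At each step contract the square to a rotor $b$ and apply (3). By Ginibre's inequality, both $G(0,b)$ and $G(y,b)$ are at most $a(n/5)A(k,n/5)$. Each step thus lowers $G(0,y)$ by at most $Ca(n)^4/a(k)^2$, and the final value is zero. Summing gives (b).

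(c) By (a) and (b), $\chi\gtrsim n^2a(n)^2\gtrsim n$ for $n\le\xi$.

Suppose $\xi<\infty$. By (5) and (6), any $j$ well-separated translates of the annulus $B_{2\xi}\setminus B_\xi$ are all crossed with probability at most $(C\varepsilon_0)^j$. Include the arms in $B_\xi(0)$ and $B_\xi(x)$ as two further factors in (5), and count paths of blocks. For small $\varepsilon_0$ this gives $G_2(0,x)\lesssim a(\xi)^2e^{-c|x|/\xi}$ when $|x|\ge2\xi$. The remaining terms of $\chi$ are bounded by (4) and (b). ∎

We shall repeatedly use the following consequences of (b), valid for $2\le n\lesssim\xi$:

$$na(n)^2\gtrsim1,\qquad\sum_{x\in B_n}a(|x|)^2\lesssim n^2a(n)^2,\qquad\sum_{x\in B_n}a(|x|)^4\lesssim n^2a(n)^4\ln n. \tag{7}$$

## IV. Results, coupled layers

### A. Upper bounds on correlations

Apply (2) with $S$ a square $B_n$ in one layer. The coefficients on the right sum to at most $2q\chi+2\sum_{|u|=n}G_2(0,u)$. If $2q\chi<1$, this is below 1 for large $n$, and iteration gives exponential decay. Together with Appendix B, this proves Theorem 1(a).

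The next bound is useful at larger couplings.

**Lemma 3.** *Let $2\le n\lesssim\xi$. Suppose that all vertical bonds within in-plane distance $n$ of $x$ or $y$ have strength at most $t$, where $t\,n^2a(n)^2\ln n\le c_0$ for a small constant $c_0$. If $x$ and $y$ have in-plane distance $d$, then*

$$G(x,y)\lesssim a(\min(n,d))^2 .$$

*Proof.* By Lemma 2(b) we may decrease $n$ until the columns of half-width $n$ through $x$ and $y$ are disjoint. Restore all bonds in these columns, with vertical strength $t$, and contract everything else to a rotor $b$. Then $G(x,y)\le G(x,b)G(y,b)$.

In one column, let $F(u)$ be the maximum over layers of the correlation between $b$ and the site at in-plane position $u$. Let $F_0(u)$ be its value at $t=0$. Equations (2) and (3) give

$$F(u)\le F_0(u)+2t\sum_v\big[G_2(u,v)+F_0(u)F_0(v)\big]F(v).$$

Since $F_0(u)\le a(\operatorname{dist}(u,\partial B_n))$, Lemma 2(b) gives $\|F_0\|_{\ell^2}^2\lesssim n^2a(n)^2\ln n$. By (4) and (7), the kernel on the right has operator norm $\lesssim c_0$. Hence $\|F\|_{\ell^2}\le2\|F_0\|_{\ell^2}$. Setting $u=0$ and using the Schwarz inequality and (7) gives $F(0)\lesssim a(n)$. ∎

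### B. Linear response of weakly attached squares

Consider disjoint planar squares $P_i$. Each is attached to the rest of the graph only by $O(s^2)$ vertical bonds of strength $t\le q$, which we call *links*. A link $e$ runs from $u_e\in P_i$ to a site $x_e$ outside all the squares. Let $\tau_i$ be the average of $\sigma$ over some subset of $P_i$, and define

$$f(u)=(\tau_i,\sigma_u)_{P_i},\qquad Y_i=t\sum_ef(u_e)\,\sigma_{x_e}.$$

**Lemma 4.** *Suppose that for each square the values $f(u_e)$ are comparable, and that for each of its links $e$,*

$$\sum_{e'}\big[G_{P_i}(u_e,u_{e'})^2+G(x_e,x_{e'})^2\big]\lesssim s^2a(s)^4\Lambda .$$

*Put $\delta=[ts^2a(s)^2]^2\Lambda$. Then*

$$\Big\|\sum_i\tau_i-\sum_iY_i\Big\|^2\le\sum_i\|\tau_i\|^2_{P_i}+C\delta\,\Big\|\sum_iY_i\Big\|^2. \tag{8}$$

*Proof.* Fix a square $P$ and drop its index. By (2), for every site $y$,

$$(\tau,\sigma_y)\le(\tau,\sigma_y)_P+(Y,\sigma_y), \tag{9}$$

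where the first term is absent for $y\notin P$. We prove a nearly matching lower bound for $y\notin P$.

A superscript $\circ$ denotes the graph with $P$ removed. Let $\zeta=Z/(Z_PZ^\circ)$. Expand the link weights in Fourier series. All terms are nonnegative, and keeping those in which a single link carries one unit gives

$$\zeta\,(\tau,\sigma_y)\ge(Y,\sigma_y)^\circ .$$

To bound $\zeta$, raise the strength $t'$ of the links from 0 to $t$. In the Villain model $t'\partial_{t'}\ln\zeta=\sum_e\langle n_e^2\rangle$, where $n_e$ is the Fourier index of the link $e$. This index has law proportional to $t'^{\,n^2}g_n$, where $g_n\in[0,1]$ is the expectation of $\cos n(\theta_{u_e}-\theta_{x_e})$ without the link. Thus $\langle n_e^2\rangle\le2t'G(u_e,x_e)+Ct'^4$. In the cosine model, $\partial_K\ln\zeta\le\sum_eG(u_e,x_e)$. In either case, (2) gives

$$\ln\zeta\lesssim t^2\sum_{e,e'}G_P(u_e,u_{e'})\,G(x_{e'},x_e)\lesssim\delta .$$

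Next apply (2) twice, first to the complement of $P$ and then to $P$:

$$(Y,\sigma_y)-(Y,\sigma_y)^\circ\le t^2\sum_{e,e'}(Y,\sigma_{x_e})\,G_P(u_e,u_{e'})\,G(x_{e'},y).$$

By the Schwarz inequality, the row sums of $G_P(u_e,u_{e'})$ and $G(x_e,x_{e'})$ are $\lesssim s^2a(s)^2\sqrt\Lambda$. Since the $f(u_e)$ are comparable, the right side is $\lesssim\delta\,(Y,\sigma_y)$. Hence

$$(\tau,\sigma_y)\ge(1-C\delta)(Y,\sigma_y). \tag{10}$$

Two applications of (9) give $\|\sum\tau_i\|^2\le\sum\|\tau_i\|^2_{P_i}+\|\sum Y_i\|^2$. Equation (10) gives $(\sum\tau_i,\sum Y_i)\ge(1-C\delta)\|\sum Y_i\|^2$. Together these are (8). ∎

### C. A weaker network

Subsections C–G prove the following statement.

**Proposition.** *Let $r_0\le r\le\xi$, where $r_0$ is a large constant. Put $\Lambda=\ln r$ and $g=a(r)^2$. If $qr^2g\ge\Lambda^{200}$, then $\liminf m_L^2\gtrsim\Lambda^{-100}g$.*

Define two lengths and two strengths:

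$$s=r\Lambda^{-2},\quad t=\frac{\Lambda^{-2}}{s^2a(s)^2};\qquad s'=r\Lambda^{-116},\quad t'=\frac{\Lambda^{-52}}{s'^2a(s')^2}.$$

Both strengths are at most $q$. Keep the even layers intact. Delete all other bonds except the following.

- **Bridges.** In layers $z\equiv1\pmod4$, keep the squares $B_\rho(p)$ with $p\in4r\mathbb Z^2$. In layers $z\equiv3\pmod 4$, keep those with $p\in(2r,2r)+4r\mathbb Z^2$. The size $\rho\in[1.2r,1.4r]$ is chosen in Subsection E.
- **Ports.** These are the in-plane regions $B_s(w)$ with $w\in(r,r)+2r\mathbb Z^2$. Each bridge covers four ports. At every port site it is linked to the layers above and below with strength $t$.
- **Vias.** A *core* is an in-plane region $B_{r/2}(p)$ with $p\in\{(2r,0),(0,2r)\}+4r\mathbb Z^2$. Cores do not meet bridges. In every odd layer, keep all squares $B_{2s'}(p')$, $p'\in p+5s'\mathbb Z^2$, that fit in a core. Link each of them up and down at the sites of $B_{s'}(p')$ with strength $t'$.

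By Ginibre's inequality, correlations in this network bound those of the original model from below. Until Subsection G, all expectations refer to the network. Its mirrors include every odd layer and the planes

$$x\in2r\mathbb Z,\qquad y\in2r\mathbb Z,\qquad x\pm y\in4r\mathbb Z .$$

Lemma 3 applies at the ports with $n=s$, and in the cores with $n=\Lambda^{25}s'$. In both cases the quantity required to be below $c_0$ is at most $1/\Lambda$. By (4) and (7), the summability hypothesis of Lemma 4 then holds, with $\delta=\Lambda^{-3}$ for bridges and $\delta=\Lambda^{-103}$ for vias.

### D. Coherence across the layers

Fix a core. For each of its vias, let $\tau$ be the average over $B_{s'}(p')$. Lemma 2 gives $f\asymp a(s')^2$ at the links and $\|\tau\|_P^2\lesssim a(s')^2\lesssim\Lambda^{116}g$.

Let $c_j$ be the $f$-weighted average of $\sigma$ over the link sites of this core in layer $2j$. Lemma 3 and (7) give

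$$\|c_j\|^2\lesssim a(\Lambda^{25}s')^2\lesssim\Lambda^{91}g .$$

The core has of order $\Lambda^{232}$ vias in layer $2j+1$. For them, $\sum Y_i=\alpha'(c_j+c_{j+1})$ with $\alpha'\asymp\Lambda^{180}$. Equation (8) yields

$$\Big\|\frac1{\alpha'}\sum\tau_i-c_j-c_{j+1}\Big\|^2\lesssim\big(\Lambda^{232+116-360}+\Lambda^{-103+91}\big)g\lesssim\Lambda^{-12}g .$$

Apply Lemma 1(a) to the mirror $z=2j+1$, with $D=c_{j+1}-c_j$ and $O=\sum\tau_i/\alpha'-2c_j$. We obtain

$$\|c_{j+1}-c_j\|^2\lesssim\mathcal E:=\Lambda^{-12}g. \tag{11}$$

We now transfer this coherence to a port adjacent to the core. Let $v_j$ be the average of $\sigma$ over that port in layer $2j$. By Lemma 2(a), $(v_j,c_j)\gtrsim g$.

Choose $J$ with $2^J\asymp\Lambda^{103}$. Let $\mathcal K$ be the maximum of $\|\sum_{j\in I}v_j\|^2/|I|$ over dyadic blocks $I\subset[0,2^J)$. Expand $\sum_{j<2^J}(v_j,c_j)$ in the orthonormal Haar basis.

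For a block $I$, the Haar coefficient of $v$ has norm at most $\sqrt{2\mathcal K}$. The coefficient of $c$ combines fewer than $|I|$ increments $c_{j+1}-c_j$, with weights at most $|I|^{1/2}$. By Lemma 1(b) and (11), its norm is $\lesssim|I|\sqrt{\mathcal E}$. Each of the $J$ levels therefore contributes $\lesssim2^J\sqrt{\mathcal K\mathcal E}$. So does the constant mode, because $\|c_j\|^2\lesssim2^J\mathcal E$. It follows that

$$g\lesssim J\sqrt{\mathcal K\mathcal E},$$

and hence $\mathcal K\ge\Lambda^{11}g$ for large $r$.

Fix a maximizing block $I$, of size $H\lesssim\Lambda^{103}$. For each port $w$, let $M_w$ be the sum of its averages over the layers $2j$, $j\in I$. All ports are related by mirrors, so $\|M_w\|$ has a common value $M$, and

$$M^2\ge H\Lambda^{11}g. \tag{12}$$

### E. Coherence along the layers

We first choose $\rho$ so that a bridge responds almost uniformly to its far ports. For a bridge centered at the origin and $0\le k\le\Lambda^2/5$, put

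$$S_k=B_{r/4+ks}\big((-r/2,0)\big),\qquad\rho_k=1.2r+ks,\qquad F_k=\sum_{u\in S_k}G_{B_{\rho_k}}\big(u,(r,r)\big).$$

The $F_k$ increase with $k$, and $F_k\asymp r^2g$ by Lemma 2. Hence $F_{k+1}\le(1+C\Lambda^{-2})F_{k-1}$ for some $k$.

Take $\rho=\rho_k$, and let $\tau$ be the average over $S_k$, which lies in the left half of the bridge. By translation and Ginibre's inequality, $|S_k|f(u)$ lies between $F_{k-1}$ and $F_{k+1}$ throughout the port at $(r,r)$. By symmetry the same holds at $(r,-r)$. Thus

$$f=f_0\big(1+O(\Lambda^{-2})\big)\quad\text{on both right ports.}$$

Moreover, $f\asymp g$ on all four ports, and $\|\tau\|_P^2\lesssim g$. Put

$$\alpha=tf_0(2s+1)^2\gtrsim\Lambda^{-2}g/a(s)^2\gtrsim\Lambda^{-4}.$$

Fix an in-plane bridge position, with right ports $1,2$ and left ports $3,4$ opposite to them. Apply Lemma 4 to all bridges at this position whose two adjacent layers are counted in $I$. They account for all but at most two of those layers. Split $\sum Y_i=Y_{\rm left}+Y_{\rm right}$ according to the ports, and set

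$$O=\frac{\sum\tau_i-Y_{\rm left}}{\alpha}-M_3-M_4,\qquad D=M_1+M_2-M_3-M_4 .$$

Since $G\ge0$, the norm of a combination of spins is at most that of the combination with larger, positive coefficients. This gives

$$\|O-D\|^2\lesssim\frac{Hg}{\alpha^2}+\Lambda^{-3}M^2+\Lambda^{-4}M^2+a(s)^2\lesssim\Lambda^{-3}M^2 .$$

The first two terms come from (8), the third from the variation of $f$, and the fourth from the two omitted layers. The last inequality uses (12).

The variable $O$ is supported to the left of the mirror through the centers of these bridges, and $D$ is odd under that mirror. Lemma 1(a) gives $\|D\|^2\lesssim\Lambda^{-3}M^2$. The Messager–Miracle-Solé inequality gives $(M_1-M_3,M_2-M_4)\ge0$, so each of these two differences has norm at most $\|D\|$.

Every pair of neighboring ports lies under a bridge of one of the two families, and a diagonal mirror exchanges the $x$ and $y$ directions. Therefore

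$$\|M_w-M_{w'}\|\lesssim\varepsilon:=\Lambda^{-3/2}M\quad\text{for neighboring ports }w,w'. \tag{13}$$

### F. From neighboring ports to large distances

We show that the error (13) accumulates only logarithmically with distance. This is a real-space variant of the sliding-scale infrared bound of Aizenman and Duminil-Copin [20].

For $x\in\mathbb Z^2$, let $V_x$ be the sum of the four $M_w$ around $4rx$. Then $\|V_x\|\ge M$, and neighboring $V_x$ differ by $O(\varepsilon)$ in norm. The function $\gamma(x)=(V_0,V_x)$ has the symmetries of the square lattice. Write $\partial_eV_x=V_{x+e}-V_x$, and define

$$D_e(y)=(\partial_eV_0,\,\partial_eV_{(0,y)}).$$

Lemma 1(b) gives $\sum_y|D_{(0,1)}(y)|\lesssim\varepsilon^2$. For $e=(1,1)$, it shows that the numbers $b(n)=|(\partial_eV_0,\partial_eV_{ne})|$ have sum $\lesssim\varepsilon^2$.

For $y\ge4$, the diagonal mirror $x_1+x_2=\lfloor y/2\rfloor+1$, in units of $4r$, separates $\partial_eV_0$ from $\partial_eV_{(0,y)}$. The Schwarz inequality for this mirror gives

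$$2|D_{(1,1)}(y)|\le b(\lfloor y/2\rfloor)+b(\lceil y/2\rceil).$$

As $D_{(1,1)}$ is even, $\sum_y|D_{(1,1)}(y)|\lesssim\varepsilon^2$.

Now $D_{(1,0)}(y)=2\gamma(0,y)-2\gamma(1,y)$ is nonnegative by the Messager–Miracle-Solé inequality. Expanding in $\gamma$ shows that

$$D_{(1,0)}(y+1)+D_{(1,0)}(y-1)=2D_{(1,1)}(y)-2D_{(0,1)}(y).$$

Hence $\sum_yD_{(1,0)}(y)\lesssim\varepsilon^2$.

The column sums $A_j=\sum_{0\le y<n}V_{(j,y)}$ therefore satisfy $\|A_{j+1}-A_j\|^2\lesssim n\varepsilon^2$. Lemma 1(b) then gives $\|A_{j+n}-A_j\|\lesssim n\varepsilon$.

Let $Q_n$ be the average of $V_x$ over $[0,n)^2$. We have shown that $Q_n$ differs by $O(\varepsilon)$ from its translate by $n$ along either axis. So $\|Q_{2n}-Q_n\|\lesssim\varepsilon$. For a power of two $n\asymp r^5$, and large $r$,

$$\|Q_n\|\ge M-C\Lambda\varepsilon\ge M/2. \tag{14}$$

### G. Long-range order

The variable $Q_n$ is supported in a slab $\Sigma$ of size $4rn\times4rn\times2H$. Since $G\ge0$, equations (12) and (14) give

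$$|\Sigma|^{-2}\sum_{x,y\in\Sigma}G(x,y)\gtrsim\Big(\frac sr\Big)^4\frac{M^2}{H^2}\gtrsim\Lambda^{-100}g .$$

By Ginibre's inequality, this lower bound also holds for the original periodic model as $L\to\infty$.

In that model $\hat G(k)\lesssim q^{-2}|k|^{-2}$ for $k\ne0$, by Appendix A. Integrating first over $k_z$ bounds the left side by

$$m_L^2+\frac{Cq^{-2}}{rn}+o(1).$$

Since $q\ge r^{-2}$, the middle term is $O(r^{-2})$. This is negligible, because $g\gtrsim1/r$. The Proposition follows. ∎

*Proof of Theorem 1(b).* If $\chi<\infty$, take $r=\xi$. Lemma 2(c) and (7) give $r^2g\asymp\chi$ and $r\lesssim\chi\lesssim r^2$. So the hypotheses of the Proposition hold when $C$ is large. If $\chi=\infty$, then $\xi=\infty$ and $qr^2g\gtrsim qr$, so any sufficiently large $r$ will do. Positivity of the moduli follows from Appendix B. ∎

*Proof of Theorem 2.* Put $X(n)=qn^2a(n)^2$. Lemma 2 gives $X(n)/X(k)\gtrsim n/k$ and $G_2(0,ne_1)\asymp a(n)^2$ for $k\le n\le\xi$.

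Let $r\ge3$ be least with $X(r)\ge(\ln r)^{200}$. The preceding proof and (7) show that $r\le\xi$ and $q^{-1/2}\le r\le q^{-2}$. By minimality, $X(r)\lesssim(\ln r)^{200}$. Also $\ell\le r$ and $X(\ell)\asymp1$. Hence $r/\ell\lesssim(\ln r)^{200}$, and the Proposition with Lemma 2(b) gives the lower bound.

For the upper bound, apply Lemma 3 with $t=q$ and $n=\ell/(C\ln\ell)$. It gives $m^2\lesssim a(n)^2\lesssim a(\ell)^2\ln\ell$. ∎

## V. Summary

We have shown that interlayer mean-field theory locates the transition of coupled rotor planes up to logarithms. For every finite anisotropy, order and stiffness in all directions persist throughout the KT phase and strictly above $T_{KT}$.

For the Villain model, the anisotropies at which order is lost, at which each modulus vanishes, and at which exponential decay begins all obey (1). Their squares differ by $O(\ln\Gamma)$, so *they differ from one another by $O(\ln\Gamma/\Gamma)$*. The single transition found in Ref. [3] at $\Gamma\le3$ thus holds asymptotically as $\Gamma\to\infty$. Our constants are too large to be useful at the anisotropies simulated there.

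For the cosine model the transition line is $\Gamma_c^2=\chi\,(\ln\chi)^{O(1)}$. Whenever $G_2(0,ne_1)=n^{-\eta+o(1)}$, Theorem 2 gives

$$m=q^{\eta/(4-2\eta)+o(1)} .$$

The value $\eta=1/4$ at $T_{KT}$ is proved for the cosine model in the first preprint of Ref. [11]. At that temperature, therefore, $m=\Gamma^{-1/7+o(1)}$.

Converting the transition line into a temperature shift requires the divergence of $\chi$, which we have not derived. If $\ln\chi\sim b\,(T-T_{KT})^{-1/2}$, as KT theory predicts, Theorem 1 fixes the leading coefficient. The shift $T_c-T_{KT}$ is then asymptotic to $b^2/(2\ln\Gamma)^2$ for the cosine model, and to $(2b/T_{KT})^2\,\Gamma^{-4}$ for the Villain model.

## Appendix A: Infrared bound

For the cosine model the bound is classical [10]. Villain interactions are treated in Ref. [21]. We give a short derivation that makes the dependence on $q$ explicit.

Fix a direction $\mu$ and a transverse momentum $p$. Let $A_n=\sum e^{ip\cdot x}\sigma_x$, summed over the $n$th plane. Let $c_n$ denote the Fourier coefficients of the bonds in direction $\mu$. We claim that

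$$\|A_1-A_0\|^2\le\kappa L^2,\qquad\kappa=\sum_n\frac{c_n^2}{c_{n+1}}\lesssim q^{-2}. \tag{A1}$$

Cut the torus into two halves along two planes of bonds, one of them between planes 0 and 1. Let $\Phi$ be the weight of one half as a function of its boundary spins. Let $\mathsf K$ be convolution with the weights of the cut bonds. Define

$$\Omega=Z^{-1/2}\mathsf K^{1/2}\Phi,\qquad R=\mathsf K^{1/2}A_1\mathsf K^{-1/2},\qquad S=\mathsf K^{1/2}\bar A_1\mathsf K^{-1/2}.$$

With $|\cdot|$ the $L^2$ norm, $(A_0,A_1)=|R\Omega|^2=|S\Omega|^2$. Also $\|A_1\|^2$ is the inner product of $S^\dagger\Omega$ and $R\Omega$. Therefore

$$\|A_1-A_0\|^2\le|S^\dagger\Omega|^2-|S\Omega|^2,$$

which is the expectation of $[S,S^\dagger]$ in $\Omega$.

In the Fourier basis this commutator is diagonal, and a bond with index $n$ contributes $c_n/c_{n+1}-c_{n-1}/c_n$. As in the proof of Lemma 4, that index has probability at most $c_n$. This proves (A1).

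Put $d_n=A_{n+1}-A_n$. Reflection positivity, in planes of sites and in planes of bonds, gives $(d_0,d_n)\le0$ for $n\ne0$. Also $\sum_n(d_0,d_n)=0$. Hence

$$(1-\cos k_\mu)\hat G(k)\le\kappa,\qquad\|A_{L/2}-A_0\|^2\le\kappa L^3/2. \tag{A2}$$

## Appendix B: Helicity moduli

Expand all bond weights in Fourier series, and let $W$ be the total integer current through a plane perpendicular to $\mu$. A twist $\phi$ per bond inserts the factor $e^{iL\phi W}$, so

$$\Upsilon_\mu=T\langle W^2\rangle/L .$$

*Order implies stiffness.* We use a Bogoliubov-type argument. Let $\mathcal P$ be the symmetric transfer operator over $L/2$ planes. Let $Q=-i\sum\partial_{\theta_x}$, and let $A$ be multiplication by $\sum\sigma_x$, both on one plane. Then

$$Z=\operatorname{tr}\mathcal P^2,\qquad Z\langle W^2\rangle=\operatorname{tr}Q^2\mathcal P^2,\qquad[Q,\mathcal P]=0,\qquad[Q,A]=A .$$

Consequently

$$\operatorname{tr}\big[(\bar A\mathcal PA-A\mathcal P\bar A)\,Q\mathcal P\big]=-\operatorname{tr}(\bar A\mathcal PA\mathcal P).$$

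The Schwarz inequality for traces gives, with $p=0$,

$$(A_0,A_{L/2})^2\le4\big\langle(\operatorname{Im}\bar A_0A_{L/2})^2\big\rangle\langle W^2\rangle\le4L^4\|A_{L/2}-A_0\|^2\langle W^2\rangle .$$

By (A2), $(A_0,A_{L/2})\ge m_L^2L^4-\kappa L^3/4$. Therefore

$$\liminf\Upsilon_\mu\ge\frac{T}{2\kappa}\,\liminf m_L^4 .$$

*Exponential decay implies vanishing stiffness.* Twist two planes of bonds a distance $L/2$ apart, independently. This gives $\langle W^2\rangle=-\sum_{e,e'}\langle j_ej_{e'}\rangle$, where $j=w'/w$ is bounded and $e,e'$ run over the two planes.

Write $\theta_x=s_x|\theta_x|$ with $|\theta_x|\le\pi$. Since $w$ decreases on $[0,\pi]$, the signs $s_x$ form an Ising ferromagnet given all $|\theta_x|$. Since $j$ is odd, $j_e$ is then a linear combination, with bounded coefficients, of the signs at the ends of $e$. Hence $|\langle j_ej_{e'}\rangle|$ is bounded by a constant times the sum of $\langle s_us_v\rangle$ over ends $u$ of $e$ and $v$ of $e'$.

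The conditional sign correlations are nonnegative, and each angle is uniformly distributed. So, for every $\epsilon>0$,

$$\langle s_us_v\rangle\le\epsilon^{-2}G(u,v)+C\epsilon .$$

Thus $\langle s_us_v\rangle\lesssim G(u,v)^{1/3}$. If $G$ decays exponentially, $\Upsilon_\mu$ vanishes exponentially in $L$.
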